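\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ima}{\mathbf{i}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\Aev}{\bA_{\mathrm{even}}}
\newcommand{\str}{\operatorname{str}}
\newcommand{\step}[1]{\medskip\noindent\underline{Step #1}.}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{Basic classes and simple type for four-manifolds with $b_1>0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

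\begin{document}

\begin{abstract}
We determine the shape of the Donaldson invariants of every $4$-manifold with $b^+>1$, with no restriction on $b_1$. If $0<b_1\leq b^+$, or if some cup product of two $1$-dimensional classes is odd, we prove that the invariants have the Kronheimer--Mrowka form in all exterior degrees below $b_1$, and that a non-zero cup product on $H^1$ forces simple type. In particular, the simple type conjecture holds when the fundamental group is $\ZZ^n$, $n\geq 2$, or an orientable surface group of positive genus.
\end{abstract}

\maketitle

\section{Introduction}

We have two aims: to find the shape of the Donaldson invariants for arbitrary $b_1$, and to prove that a large class of $4$-manifolds with $b_1>0$ are of simple type.

Throughout, $X$ is a smooth, closed, connected, oriented $4$-manifold with $b^+>1$ and a homology orientation, and $Q$ is its intersection form. Coefficients are complex unless indicated, and we identify $H_2$ with $H^2$. An integral class is \emph{odd} if it has odd intersection with some integral class. For $w\in H^2(X;\ZZ)$ the Donaldson invariants \cite{KM} form a linear map
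$$
D^w_X:\bA(X)=\Aev(X)\otimes\Lambda^*H_1(X)\to\CC,\qquad \Aev(X)=\operatorname{Sym}^*(H_0(X)\oplus H_2(X)),
$$
where $H_i(X)$ has degree $4-i$. Let $x$ be the class of a point. Then $X$ is of \emph{simple type} if every $D^w_X$ vanishes on the ideal generated by $x^2-4$. It is of \emph{strong simple type} if they also vanish on the ideal generated by $H_1(X)$. The simple type conjecture asserts that every $X$ is of simple type.

For simple type and $b_1=0$, the structure of $D^w_X$ is due to Kronheimer and Mrowka \cite{KM} and to Fintushel and Stern \cite{FS}. Mu\~noz extended it to strong simple type \cite[theorem 2]{basic}. For general $X$ he proved \cite{hff}, \cite[theorem 6]{basic} that $D^w_X$ is killed by a power of $x^2-4$ and that, for homogeneous $z\in\Lambda^*H_1(X)$ and $D\in H_2(X)$,
\begin{equation}\label{eq:munoz}
D^w_X(ze^{D+\lambda x})=e^{Q(D)/2+2\lambda}\sum_K p_K(D,\lambda)e^{K\cdot D}+e^{-Q(D)/2-2\lambda}\sum_K q_K(D,\lambda)e^{\ima K\cdot D}.
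\end{equation}
Here $K$ runs over a finite set of characteristic classes (taken modulo torsion) independent of $w$, and $p_K,q_K$ are undetermined polynomials depending on $z$ and $w$. He later obtained adjunction inequalities involving their degrees \cite{adj}. For $b_1=0$ he found their dependence on $D$ and $w$ \cite{nonsimple}, confirming the shape predicted in \cite{KM2,MW}. For $b_1>0$ a formula was predicted on physical grounds in \cite{MM,LM}; we know of no proof of its shape.

To state our results, write $D^w_X=D^w_{X,+}+D^w_{X,-}$, where $D^w_{X,\pm}$ is killed by a power of $x\mp2$. Let $\iota$ be the automorphism of $\bA(X)$ which multiplies elements of degree $k$ by $\ima^{k/2}=e^{\pi\ima k/4}$, and put $d_0=-w^2-\frac32(1-b_1+b^+)$. Since $D^w_X$ is supported in degrees $2d_0$ modulo $8$,
\begin{equation}\label{eq:sym}
D^w_X\circ\iota=\ima^{d_0}D^w_X,\qquad D^w_{X,-}=\ima^{-d_0}D^w_{X,+}\circ\iota .
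\end{equation}
So it suffices to describe $D^w_{X,+}$, in which we may insert elements of
$$
\cA=\cO\otimes\Lambda^*H_1(X),\qquad \cO=\CC[[x-2]].
$$
Let $\theta:H_2(X)\to\Lambda^2H_1(X)$ be dual to the cup product. If $\Sigma$ is a surface with symplectic basis $\{\gamma_i\}$, then $\theta(\Sigma)=\sum\gamma_i\gamma_{g+i}$. Define two elements of $\cO$, both with constant term $1$, by
$$
\omega={}_2F_1\Big(\frac12,\frac12;1;\frac{2-x}{4}\Big),\qquad \tau=\frac x2+(x^2-4)\frac{\omega'}{\omega}.
$$

\begin{thm}\label{thm:struct}
Let $X$ be any $4$-manifold with $b^+>1$. There are finitely many characteristic classes $K$ and linear forms $S_K:\cA\to\CC$, independent of $w$ and killed by a power of $x-2$, such that
$$
D^w_{X,+}(a\,e^{D})=\sum_K(-1)^{\frac{K\cdot w+w^2}{2}}\,S_K\Big(a\,\exp\Big(\frac{\tau\,Q(D)}2+\frac{K\cdot D+\omega'\,\theta(D)}{\omega}\Big)\Big)
$$
for all $w\in H^2(X;\ZZ)$, $a\in\cA$ and $D\in H_2(X)$.
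\end{thm}

For $b_1=0$ this is the theorem of \cite{nonsimple}. Our main result says that for $b_1>0$ most of the freedom left in this formula does not occur. Let $I(X)\subset H_1(X)$ be the span of the cap products $\phi\cap D$, with $\phi\in H^1(X)$ and $D\in H_2(X)$. It is the annihilator of $\{\psi\in H^1(X):\psi\cup H^1(X)=0\}$, and $\theta$ takes values in $\Lambda^2I(X)$.

\begin{thm}\label{thm:main}
Let $X$ be a $4$-manifold with $b^+>1$. Suppose either that $0<b_1\leq b^+$, or that $\phi\cup\psi$ is odd for some $\phi,\psi\in H^1(X;\ZZ)$. Then the following hold for all $w$.
\begin{enumerate}
\item If $z\in\Lambda^jH_1(X)$ and $j<b_1$, the polynomials in \eqref{eq:munoz} are constants:
\begin{multline*}
D^w_X(ze^{D+\lambda x})=\sum_K(-1)^{\frac{K\cdot w+w^2}{2}}S_K(z)\\
\cdot\Big(e^{Q(D)/2+2\lambda+K\cdot D}+\ima^{3j/2-d_0}e^{-Q(D)/2-2\lambda+\ima K\cdot D}\Big).
\end{multline*}
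\item $D^w_X(\delta z)=0$ for all $\delta\in I(X)$ and $z\in\bA(X)$.
\item If the cup product on $H^1(X)$ is non-zero, $X$ is of simple type. If $I(X)=H_1(X)$, then $X$ is of strong simple type.
\end{enumerate}
\end{thm}

The case $z=1$ is the Kronheimer--Mrowka formula, with no assumption of simple type.

\begin{cor}\label{cor:pi}
If $b^+>1$ and $\pi_1(X)$ is $\ZZ^n$, $n\geq2$, or the fundamental group of a closed orientable surface of positive genus, then $X$ is of strong simple type.
\end{cor}

Earlier proofs of simple type use geometric hypotheses, such as a decomposition along a surface \cite{hff}. The closest result we know with homological hypotheses is that of Kato, Nakamura and Yasui \cite{KNY}, which concerns the Seiberg--Witten invariants modulo $2$. We deduce theorem~\ref{thm:main} from a statement about a single class in $H^1$.

\begin{defn}\label{def:adm}
A primitive class $\phi\in H^1(X;\ZZ)$ is \textbf{admissible} if, in $X$ or in some blow-up of $X$, it is dual to a connected oriented hypersurface containing a closed oriented surface whose class in the $4$-manifold is odd.
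\end{defn}

\begin{thm}\label{thm:van}
Let $b^+>1$ and let $\phi$ be admissible. Then for all $w$:
\begin{enumerate}
\item $D^w_X((x^2-4)z)=0$ for $z\in\Aev(X)\otimes\Lambda^*\ker\phi$;
\item $D^w_X((\phi\cap D)z)=0$ for $z\in\bA(X)$ and $D\in H_2(X)$.
\end{enumerate}
\end{thm}

\begin{rem}
We do not prove the simple type conjecture in general. The invariants of $X$ are those of $X\#(S^1\times S^3)$ with the new loop inserted \cite[remark 4]{basic}, so the case $j=b_1$ omitted from theorem~\ref{thm:main}(1) contains the conjecture for $b_1=0$. The conclusions of theorem~\ref{thm:main} hold whenever admissible classes span $H^1(X)$. We do not know whether they hold in the remaining cases, where $b_1>b^+$ and $2$-torsion intervenes (see proposition~\ref{prop:adm}). Nor do we identify the $S_K$ with Seiberg--Witten invariants.
\end{rem}

There are two main ingredients. The first is an exact solution of the relations in the Floer homology of $\Sigma\times S^1$, given in section~\ref{sec:floer}. In section~\ref{sec:basic} we combine it with \eqref{eq:munoz} and the blow-up formula to prove theorem~\ref{thm:struct}. The second, in section~\ref{sec:trace}, expresses the invariants as traces on the Fukaya--Floer complex of a non-separating hypersurface. Such traces see the eigenvalues of the point class but not its nilpotent part. This leads to theorems~\ref{thm:main} and~\ref{thm:van} in section~\ref{sec:simple}.

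\section{Floer homology of $\Sigma\times S^1$ and blow-ups}\label{sec:floer}

For $\varepsilon=\pm1$ define polynomials $\zeta^\varepsilon_k(\alpha,\beta,\gamma)$ by $\zeta^\varepsilon_0=1$ and
$$
\zeta^\varepsilon_{k+1}=\alpha\zeta^\varepsilon_k+k^2\big(\beta+(-1)^k8\varepsilon\big)\zeta^\varepsilon_{k-1}+2k(k-1)\gamma\zeta^\varepsilon_{k-2}.
$$
Let $\Sigma\subset X$ be a surface of genus $g\geq1$ with $\Sigma^2=0$ and $w\cdot\Sigma$ odd. Let $\bA(\Sigma^\perp)$ be the subalgebra generated by $x$, $H_1(X)$ and $\Sigma^\perp\subset H_2(X)$. Mu\~noz's presentation of $HF^*(\Sigma\times S^1)$ and the gluing theorem \cite[sections 3--5]{ring} give the case $\varepsilon=1$ of
\begin{equation}\label{eq:rel}
(D^w_X+\varepsilon D^{w+\Sigma}_X)\big(\zeta^\varepsilon_k(2\Sigma,-4x,-2\theta(\Sigma))\,z\big)=0,\qquad k\geq g,\ z\in\bA(\Sigma^\perp).
\end{equation}
The case $\varepsilon=-1$ follows from \eqref{eq:sym}, because $d_0(w+\Sigma)\equiv d_0(w)+2\pmod 4$ and $\zeta^-_k(\ima\alpha,-\beta,-\ima\gamma)=\ima^k\zeta^+_k(\alpha,\beta,\gamma)$.

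We solve these relations with a generating function, as is done for the classical cohomology ring in \cite{KN}.

\begin{lem}\label{lem:res}
Let $B$ be a finite dimensional commutative local $\CC$-algebra and let $\alpha,\beta,\gamma\in B$, with $\beta+8$ nilpotent. Put $x=-\beta/4$. If $\zeta^\varepsilon_k(\alpha,\beta,\gamma)=0$ for all large $k$, then
$$
\alpha\,\omega(x)+\gamma\,\omega'(x)=4r
$$
for an integer $r$ with $(-1)^{r+1}=\varepsilon$.
\end{lem}

\begin{proof}
Let $f_0$ and $f_1$ be the even and odd parts of the polynomial $\sum\zeta_k^\varepsilon t^k/k!$. With $\beta_0=\beta-8\varepsilon$ and $\beta_1=\beta+8\varepsilon$, the recursion reads
$$
(1-\beta_jt^2)f_j'-\beta_jtf_j=(\alpha+2\gamma t^2)f_{1-j},\qquad j=0,1.
$$
One of the $\beta_j$ is nilpotent and the other is a unit. Hence there are square roots $y_j=\sqrt{1-\beta_jt^2}$ in $B((t^{-1}))$. We choose them so that $y=y_0y_1$ is $4t+\cdots$ modulo the maximal ideal. Then $G_\pm=y_0f_0\pm y_1f_1$ satisfy
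$$
G_\pm'=\pm\frac{\alpha+2\gamma t^2}{y}\,G_\pm .
$$
The product $G_+G_-$ is a polynomial with zero derivative and constant term $1$, so $G_+$ is a unit.

Any unit of $B((t^{-1}))$ has the form $ct^r(1+g_1)(1+g_2)$, where $c\in\CC^*$, $g_1\in t^{-1}\CC[[t^{-1}]]$ and $g_2$ is nilpotent. The last two factors have logarithms. Therefore the coefficient of $t^{-1}$ in $G_+'/G_+=(\alpha+2\gamma t^2)/y$ is the integer $r$. If $\varepsilon=1$, then $y_0$ is odd in $t$ and $y_1$ is even, so $G_+$ and $r$ are odd. If $\varepsilon=-1$, the parities of the $y_j$ are exchanged and $r$ is even.

Now $y^2=(1+4(x-2)t^2)(1+4(x+2)t^2)$. By the binomial theorem and Pfaff's transformation, the coefficient of $t^{-1}$ in $1/y$ is
$$
\frac1{2\sqrt{x+2}}\;{}_2F_1\Big(\frac12,\frac12;1;\frac{x-2}{x+2}\Big)=\frac{\omega}4 .
$$
Since $\partial_t(t^3/y)=t^2/y-\frac12\partial_x(1/y)$, the coefficient of $t^{-1}$ in $t^2/y$ is $\omega'/8$. The lemma follows.
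\end{proof}

\begin{prop}\label{prop:floer}
For $\Sigma$ and $w$ as above and $\varepsilon=\pm1$, there is a finite set of integers $r$, all with $(-1)^{r+1}=\varepsilon$, such that
$$
(D^w_{X,+}+\varepsilon D^{w+\Sigma}_{X,+})\Big(z\prod_r\big(\omega\,\Sigma-\omega'\,\theta(\Sigma)-2r\big)\Big)=0,\qquad z\in\bA(\Sigma^\perp).
$$
\end{prop}

\begin{proof}
By \eqref{eq:rel}, $\CC[\alpha,\beta,\gamma]$ acts on the restriction of this functional to $\bA(\Sigma^\perp)$ through its quotient by $(\beta+8)^N$, $\gamma^N$ and the $\zeta^\varepsilon_k$, $k\geq g$, for some $N$. The quotient is finite dimensional, as $\zeta_g^\varepsilon$ is monic in $\alpha$. Apply lemma~\ref{lem:res} to each of its local factors, and take each resulting value of $r$ once.
\end{proof}

Next let $\tilde X=X\#\CPb$, with exceptional class $E$. The blow-up formula \cite{FSbl} states that, for $z\in\bA(X)$,
$$
D^w_{\tilde X}(ze^{tE})=D^w_X\big(z\,e^{-t^2x/6}\sigma_3(t)\big),\qquad D^{w+E}_{\tilde X}(ze^{tE})=D^w_X\big(z\,e^{-t^2x/6}\sigma(t)\big).
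$$
The Weierstrass functions here belong to the cubic with roots $e_3=-x/3$ and $e_{1,2}=x/6\pm\frac12\sqrt{x^2-4}$. We need their expansions at $x=2$ (compare \cite{GZ,nonsimple}).

\begin{lem}\label{lem:theta}
There are $c_n\in(x-2)^{(n^2-1)/8}\cO$, for $n$ odd, with $c_1$ a unit, such that
\begin{align*}
e^{-t^2x/6}\sigma_3(t)&=e^{-\tau t^2/2}\sum_n c_ne^{nt/\omega},\\
e^{-t^2x/6}\sigma(t)&=e^{-\tau t^2/2}\sum_n(-1)^{\frac{n-1}2}c_ne^{nt/\omega}.
\end{align*}
\end{lem}

\begin{proof}
For $x$ near $2$, let $\varpi$ be the half-period near $\pi\ima/2$; it corresponds to $e_3$. Let $\eta$ be the associated quasi-period and $p$ the nome, and let $\vartheta_j$ be the theta functions of \cite{WW}. The differences $e_3-e_1$ and $e_3-e_2$ are, in some order, $(\pi/2\varpi)^2\vartheta_3^4$ and $(\pi/2\varpi)^2\vartheta_4^4$. Their product is $1$ and their sum is $-x$. Hence
$$
\frac{2\varpi}{\pi\ima}=\vartheta_3\vartheta_4,\qquad x=\frac{\vartheta_3^4+\vartheta_4^4}{\vartheta_3^2\vartheta_4^2}=2+64p^2+\cdots .
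$$
By Landen's transformation, $\vartheta_3\vartheta_4$ and $(2-x)/4$ are the values of $\vartheta_3^2$ and of $k^2=\vartheta_2^4/\vartheta_3^4$ at the nome $-p^2$. Jacobi's formula $\vartheta_3^2={}_2F_1(\frac12,\frac12;1;k^2)$ therefore gives $2\varpi=\pi\ima\,\omega$.

With $v=t/(\ima\omega)$, and using $\vartheta_1'=\vartheta_2\vartheta_3\vartheta_4$, we have
$$
\sigma_3(t)=e^{\eta t^2/2\varpi}\frac{\vartheta_2(v)}{\vartheta_2},\qquad \sigma(t)=e^{\eta t^2/2\varpi}\frac{\ima\,\vartheta_1(v)}{\vartheta_2}.
$$
This gives the expansions, with $c_n=p^{n^2/4}/\vartheta_2$ and with $x/3-\eta/\varpi$ in place of $\tau$. Finally, the classical formula
$$
\Delta\,d\varpi=-\tfrac1{12}\varpi\,d\Delta+\tfrac32\eta\,(3g_3\,dg_2-2g_2\,dg_3)
$$
applies with $\Delta=16(x^2-4)$ and $3g_3\,dg_2-2g_2\,dg_3=-\frac{32}3dx$. It gives $(x^2-4)\varpi'=-x\varpi/6-\eta$, that is, $x/3-\eta/\varpi=\tau$.
\end{proof}

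\section{Basic classes}\label{sec:basic}

This section proves theorem~\ref{thm:struct}. We work modulo a large power of $x-2$, so that $\cA$ and its dual $\cA^*$ are finite dimensional. The even part of $\cA$ acts on $\cA^*$. By \eqref{eq:munoz},
$$
D^w_{X,+}(ae^D)=\sum_K\Phi^w_K(D)(a),
$$
where $\Phi^w_K(D)$ is $e^{Q(D)/2+K\cdot D}$ times a polynomial map $H_2(X)\to\cA^*$. This decomposition is unique, since distinct exponentials are independent over the polynomials. Put
$$
e_K(D)=\exp\Big(\frac{\tau Q(D)}2+\frac{K\cdot D+\omega'\theta(D)}\omega\Big),\qquad S^w_K(D)=(-1)^{\frac{K\cdot w+w^2}2}e_K(D)^{-1}\Phi^w_K(D).
$$
As $\tau-1$, $\omega-1$ and $\theta(D)$ are nilpotent, $S^w_K(D)$ is a polynomial in $D$. We must show that it depends neither on $D$ nor on $w$.

\step1 \emph{$S^w_K$ depends only on $w$ modulo $2H^2(X;\ZZ)$, and on the blow-up}
\begin{equation}\label{eq:bl}
S^{w+kE}_{K-nE}(D+tE)=c_nS^w_K(D),\qquad k\in\ZZ,\ n\text{ odd}.
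\end{equation}

The first assertion holds because $D^{w+2v}_X=(-1)^{v^2}D^w_X$ and $K$ is characteristic. For the second we may take $k=0$ or $1$. We have $e_{K-nE}(D+tE)=e_K(D)e^{-\tau t^2/2+nt/\omega}$, and replacing $w$ by $w+E$ multiplies the sign attached to $K-nE$ by $(-1)^{(n-1)/2}$. So \eqref{eq:bl} follows from lemma~\ref{lem:theta}.

\step2 \emph{Let $\Sigma\in H^2(X;\ZZ)$ have $\Sigma^2=0$ and $w\cdot\Sigma$ odd, and suppose that it is not proportional to the difference of two distinct classes in \eqref{eq:munoz}. Then $\partial_\Sigma S^w_K=0$ and $S^{w+\Sigma}_K=S^w_K$ on $\Sigma^\perp$.}

Insertion of $\Sigma$ corresponds to the derivative $\partial_\Sigma$, which is tangent to $\Sigma^\perp$. Put $L=\omega\partial_\Sigma-\omega'\theta(\Sigma)$. The classes $K$ have distinct restrictions to $\Sigma^\perp$. So proposition~\ref{prop:floer} shows that, on this hyperplane, $\prod_r(L-2r)$ kills each $\Phi^w_K+\varepsilon\Phi^{w+\Sigma}_K$ separately.

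Since $\partial_\Sigma Q=0$ on $\Sigma^\perp$, the operator $L-K\cdot\Sigma$ acts nilpotently on such a term. Hence every factor with $2r\neq K\cdot\Sigma$ is invertible on it. It follows that $L-K\cdot\Sigma$ kills both terms, and that the term with $\varepsilon=(-1)^{K\cdot\Sigma/2}$ vanishes. Thus on $\Sigma^\perp$
$$
\omega\,\partial_\Sigma\Phi^w_K=(K\cdot\Sigma+\omega'\theta(\Sigma))\Phi^w_K,\qquad \Phi^{w+\Sigma}_K=(-1)^{K\cdot\Sigma/2+1}\Phi^w_K .
$$
These are the two assertions.

\step3 \emph{$S^w_K(D)$ does not depend on $D$.}

Take any $T\in H^2(X;\ZZ)$ with $T^2=m>0$, and blow up $m$ points. On $\tilde X$ put $\Sigma_0=T-E_1-\cdots-E_m$, and let $\tilde w$ be whichever of $w$ and $w+E_1$ is odd on $\Sigma_0$. For integral $v$ with $v^2$ odd, the class
$$
\Sigma_v=v^2\,\Sigma_0-2(v\cdot\Sigma_0)\,v
$$
has square zero and is congruent to $\Sigma_0$ modulo $2$. Such $v$ are Zariski dense in $H_2(\tilde X)$. The image of the polynomial map $v\mapsto\Sigma_v$ contains every null vector not orthogonal to $\Sigma_0$. As $b_2(\tilde X)\geq3$, the null cone is irreducible of dimension at least $2$. So the $\Sigma_v$ to which step 2 applies are Zariski dense in it.

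Put $\tilde K=K-\sum E_i$ and $S=S^{\tilde w}_{\tilde K}$. By density, $\partial_\Sigma S(D)=0$ whenever $\Sigma^2=\Sigma\cdot D=0$. If $Q(D)\neq0$, then $D^\perp$ is spanned by null vectors. Hence $S$ is constant on each of the connected quadrics $Q=c$, $c\neq0$. On the other hand, \eqref{eq:bl} gives
$$
S\big(D+\textstyle\sum t_iE_i\big)=c_1^mS^w_K(D),
$$
so $S$ is constant along lines in the direction $E_1$, on which $Q$ takes all values. Therefore $S$ is constant, and so is $S^w_K$ because $c_1$ is a unit.

\step4 \emph{$S^w_K$ does not depend on $w$.}

We argue as in \cite[section 3]{basic}. With the notation of step 3, steps 1 and 2 give $S^{\tilde w+\Sigma_0}_{\tilde K}=S^{\tilde w}_{\tilde K}$. By \eqref{eq:bl} this says $S^{w+T}_K=S^w_K$. Every integral class is congruent modulo $2$ to a class $T$ of positive square, so the proof is complete. \qed

\section{Fukaya--Floer theory on a non-separating hypersurface}\label{sec:trace}

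Let $Y\subset X$ be a connected, oriented, non-separating hypersurface, and suppose that $w$ is odd on some surface in $Y$. Suppose also that $w$ is odd on an exceptional sphere, so that $D^w_X$ is computed directly from moduli spaces on $X$. Let $W$ be $X$ cut open along $Y$, with two cylindrical ends attached. We use $U(2)$-bundles $P$ with $c_1=w$, connections with fixed determinant, and gauge transformations of determinant one.

We rely on the following foundations of Floer theory \cite{Do}, \cite[section 3]{KM3}. They hold after a small holonomy perturbation, which we fix once and for all.
\begin{itemize}
\item There are finitely many critical points on $Y$, all irreducible and non-degenerate. They span a $\ZZ/2$-graded complex vector space $V$.
\item The moduli spaces $M(a,b)$ on $\RR\times Y$ and $M_W(a,b)$ on $W$ are regular and coherently oriented. By unique continuation, solutions are irreducible on every slice of the cylinder and on every slice far along the ends.
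\item A sequence of solutions of bounded index, on $\RR\times Y$, on $W$, or on $X$ with neck length tending to infinity, subconverges to a broken solution. Up to gauge, convergence is uniform on compact sets away from finitely many bubble points, and each of these lowers the dimension by at least $8$.
\item Broken solutions without bubbles can be glued.
\end{itemize}

We need a version of the Fukaya--Floer complex \cite{Fu,BD,DX} in which loops as well as surfaces may cross $Y$. Let $Z_1,\dots,Z_n\subset X$ be closed oriented submanifolds of dimension at most $2$, in general position and cylindrical near $Y$. The sets $C_i=Z_i\cap Y$ are then disjoint, and the codimensions of the $Z_i$ through any point add up to at most $4$.

The trace-free part of the holonomy of $A$ around a loop based at $p$ lies in $\mathfrak{sl}(P_p)$. If $A$ is irreducible, these elements span $\mathfrak{sl}(P_p)$. Following the device of \cite{Kr}, we average them over small smooth families of loops based at $p$, chosen so that any point other than $p$ is missed by almost all the loops. For $p$ in a cylindrical region we use only loops in the slice through $p$, in a translation invariant way. For the other $p$ we use loops in a fixed large compact part of $W$.

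For each $i$, take two generic rapidly convergent linear combinations $f_i(A,p)$ and $f'_i(A,p)$ of these averages, with coefficients depending on $p\in Z_i$. A \emph{marking of type $i$} on $A$ is a point
$$
(p,[\xi:\xi'])\in Z_i\times\mathbb{CP}^1\qquad\text{with}\qquad \xi f_i(A,p)+\xi'f'_i(A,p)=0 .
$$
On $W$ and on the cylinder, $Z_i$ is continued as $\RR\times C_i$. Requiring a marking lowers the dimension by $4-\dim Z_i$. It represents the slant product of $c_2$ of the complexified universal adjoint bundle with $[Z_i]$, which is $4\mu(Z_i)$. We therefore count each marking with weight $1/4$.

For $J\subset\{1,\dots,n\}$, let $M(a,b;J)$ and $M_W(a,b;J)$ be the spaces of solutions with one marking of each type in $J$. The averages span the fibres, and the choices for different $i$ are independent. So all these spaces are cut out transversally, and in particular constant solutions have no markings.

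By dominated convergence, a limit of markings is a marking unless the marked points converge to a bubble point. A bubble can thus release conditions of total codimension at most $4$, while it costs at least $8$. Hence
\begin{equation}\label{eq:count}
\text{a piece of a limit which contains a bubble has formal dimension}\geq4 .
\end{equation}
On the closed manifold, this is the estimate needed for the usual cobordism argument. That argument allows us to deform the metric, the perturbation and the sections, until the $f_i,f'_i$ involve only loops in the neighbourhoods used in \cite{KM}. So counting marked solutions on $X$ computes $D^w_X$.

Let $t_i$ be supercommuting variables with $t_i^2=0$, where $t_i$ has the parity of $\dim Z_i$. Let $d_J,F_J\in\operatorname{End}V$ count the isolated points of $M(a,b;J)/\RR$ and of $M_W(a,b;J)$, and put
$$
\bd=\sum_Jt_Jd_J,\qquad \bF=\sum_Jt_JF_J,\qquad t_J=\prod_{i\in J}t_i .
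$$
We use product orientations. Reordering the cycles and moduli spaces then produces the Koszul signs, which are the signs obeyed by the $t_i$. The operator $\bd$ is odd and $\bF$ is homogeneous. Brackets denote supercommutators, $\str$ is the supertrace on $V$, and $\partial_j=\partial/\partial t_j$.

Trace formulae for non-separating hypersurfaces are a familiar feature of Floer theories; see for instance \cite{DX,LRS,Ze}. The form we need is the following.

\begin{prop}\label{prop:trace}
We have $\bd^2=0$ and $[\bd,\bF]=0$. If $Z_j$ is a loop and $m\geq0$, or $Z_j$ is a surface and $m=1$, then
$$
\str\big((\partial_j\bd)^m\,\bF\big)\equiv\frac12\,D^w_X\Big((\pm C_j)^m\prod_i(1+t_iZ_i)\Big)\pmod{t_j},
$$
for a suitable homology orientation. Once orientation conventions are fixed, the sign depends only on $\dim Z_j$.
\end{prop}

\begin{proof}
The formal dimensions of the pieces of a limit add up to the original dimension. A cylinder piece without bubbles which is marked or non-constant has dimension at least $1$, because of translations. With \eqref{eq:count}, this shows that the counts $d_J$ and $F_J$ are finite. It also shows that the ends of the one-dimensional spaces $M(a,b;J)/\RR$ and $M_W(a,b;J)$ are the once broken solutions, with $J$ divided between the two pieces. Counting these ends gives the first two identities.

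For the last one, fix $J$ with $j\notin J$. Give $X$ a neck of length $l$ along $Y$, and choose $m$ slices dividing it into equal parts. Compute $D^w_X(C_j^m\prod_{i\in J}Z_i)$ using markings of the types in $J$ together with one marking on the copy of $C_j$ in each slice. For the latter, use the sections $f_j,f'_j$. The general position condition still holds, so \eqref{eq:count} applies.

As $l\to\infty$, marked solutions converge to a solution on $W$ together with a chain of solutions on the cylinder, which closes up into a cycle. The $m$ slices lie in different pieces, so each type of marking occurs at most once on each piece. The total formal dimension is $0$. Every piece has dimension at least $0$, a non-constant or marked cylinder piece containing none of the slices has dimension at least $1$, and a piece with a bubble has dimension at least $4$. So the limit consists of an isolated marked solution on $W$ and exactly $m$ isolated marked solutions on the cylinder, one for each slice.

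Translation identifies the solutions having a marking on $\{0\}\times C_j$ with the solutions having a marking on $\RR\times C_j$, taken modulo $\RR$. Thus each of the $m$ cylinder pieces is counted by $\pm\partial_j\bd$.

Conversely, for large $l$ each such configuration glues to exactly two marked solutions. Indeed, the stabilisers are $\pm1$, and the pieces form a single cycle. The two solutions differ by tensoring with the real line bundle dual to $Y$. Its class has an integral lift, so this operation preserves orientations \cite{Do1}. Closing up the cycle at the critical point $a$ contributes the usual sign $(-1)^{\deg a}$. Summing over $a$ and $J$ gives the formula.
\end{proof}

\section{Simple type manifolds}\label{sec:simple}

We begin with some linear algebra. Let $\KK$ be an algebraically closed field containing $\CC$, with a derivation denoted by a dot, and let $s$ be an odd variable. Consider matrices
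$$
\bd=d+su,\qquad \bF=F+sH,\qquad d,u,F,H\in\KK\otimes\operatorname{End}V,
$$
with $\bd$ odd, $\bF$ homogeneous, $\bd^2=0$ and $[\bd,\bF]=0$. Then $u$ and $F$ are chain maps for $d$, and $H$ is a homotopy between $uF$ and $Fu$. So they induce commuting maps on the homology $\mathcal H$ of $d$. Let $\chi_\kappa$ be the supertrace of $F$ on the generalised eigenspace of $u$ in $\mathcal H$ with eigenvalue $\kappa$.

\begin{lem}\label{lem:lin}
We have $\str(u^mF)=\sum_\kappa\chi_\kappa\kappa^m$ for all $m\geq0$, and $\str(\dot\bd\,\bF)=s\sum_\kappa\chi_\kappa\dot\kappa$.
\end{lem}

\begin{proof}
The supertrace of a chain map may be computed on homology. There $(u^m-\kappa^m)F$ is nilpotent on the generalised $\kappa$-eigenspace, which gives the first formula.

An even change of basis $g$ over $\KK$ alters $\dot\bd$, up to conjugation, by $[g^{-1}\dot g,\bd]$. This does not affect $\str(\dot\bd\,\bF)$, because $[\bd,\bF]=0$. Choose a homogeneous basis adapted to a splitting $\KK\otimes V=\mathcal H\oplus B\oplus B'$, in which $d$ vanishes on $\mathcal H\oplus B$ and is the identity matrix from $B'$ to $B$. Choose it also so that the map induced by $u$ on $\mathcal H$ is in Jordan form. Then $\dot d=0$, so $\str(\dot\bd\,\bF)=s\str(\dot uF)$. Moreover $\dot u$ is a chain map. It induces on $\mathcal H$ the derivative of the Jordan matrix, which is the scalar $\dot\kappa$ on each generalised eigenspace. The second formula follows.
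\end{proof}

\noindent\emph{Proof of theorem~\ref{thm:van}.} Since $D^w_X$ is the restriction of $D^w_{\tilde X}$, we may replace $X$ by a blow-up. So we may assume that there are a hypersurface $Y$ dual to $\phi$ and a class $w$ as in section~\ref{sec:trace}. We treat this $w$ first.

\step1 \emph{The trace identities.}

Fix an integral class $D$, and put $\delta=\phi\cap D$, which is $\pm[D\cap Y]$. Fix a loop $\ell$ meeting $Y$ once. Let $z$ be a product of points and of loops disjoint from $Y$; such products span $\CC[x]\otimes\Lambda^*\ker\phi$.

For each $n$, apply proposition~\ref{prop:trace} to the following cycles: the loop $\ell$, with variable $s$; generic copies $D_1,\dots,D_n$ of a surface representing $D$, with variables $t_1,\dots,t_n$; and the factors of $z$. The variables of the last group do not occur in $\bd$, and we replace $\bF$ by the coefficient of their product. This gives $\bd=d+su$ and $\bF=F+sH$ over
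$$
R_n=\CC[t_1,\dots,t_n]/(t_1^2,\dots,t_n^2),
$$
with $\bd^2=0$ and $[\bd,\bF]=0$.

Put $t=\sum t_i$, so that $\prod(1+t_iD)=e^{tD}$, and give $R_n$ the derivation $\sum t_i\partial_i$. Multiplying by $t_j$ removes the ambiguity modulo $t_j$ in proposition~\ref{prop:trace}. So that proposition yields
\begin{align}
\str(u^mF)&=\pm\tfrac12D^w_X\big((\pm x)^mz\,e^{tD}\big),\qquad m\geq0,\label{eq:t1}\\
\str(\dot\bd\,\bF)&=\pm\tfrac t2D^w_X\big(\delta\,(1\pm s\ell)\,z\,e^{tD}\big),\label{eq:t2}
\end{align}
with signs independent of $m$ and $n$.

\step2 \emph{We may work over a field.}

The space $V$ does not depend on $n$. So the matrices for all $n$ together define matrices over $R=\prod_nR_n$, satisfying the same identities. As $t^n\neq0$ in $R_n$, the ring $\CC[[t]]$ embeds in $R$, and the derivation restricts to $t\,d/dt$ on it.

Choose a prime ideal $\mathfrak p\subset R$ containing no non-zero element of $\CC[[t]]$. Let $\mathfrak q$ be the kernel of the Taylor homomorphism
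$$
R\to(R/\mathfrak p)[[h]],\qquad f\mapsto\sum_k f^{(k)}h^k/k!,
$$
where $f^{(k)}$ is the $k$-th derivative. Then $\mathfrak q$ is prime, is stable under the derivation, and lies in $\mathfrak p$. Let $\KK$ be the algebraic closure of the fraction field of $R/\mathfrak q$. The derivation extends to $\KK$, the ring $\CC[[t]]$ embeds in $\KK$, and all the identities of step 1 hold over $\KK$.

\step3 \emph{Vanishing for the chosen $w$.}

Some power $(x^2-4)^N$ kills $D^w_X$. By \eqref{eq:t1} and lemma~\ref{lem:lin},
$$
\sum_\kappa\chi_\kappa(\kappa^2-4)^N\kappa^m=0\qquad\text{for all }m\geq0 .
$$
Hence $\chi_\kappa=0$ unless $\kappa=\pm2$. For these two values, $\kappa^2-4=0$ and $\dot\kappa=0$. So lemma~\ref{lem:lin} gives $\str((u^2-4)F)=0$ and $\str(\dot\bd\,\bF)=0$. By \eqref{eq:t1} and \eqref{eq:t2},
\begin{equation}\label{eq:van}
D^w_X\big((x^2-4)z\,e^{tD}\big)=0,\qquad D^w_X(\delta z\,e^{tD})=D^w_X(\delta\ell z\,e^{tD})=0 .
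\end{equation}
Each coefficient of a power of $t$ is polynomial in $D$, so these equations hold for all $D\in H_2(X)$.

\step4 \emph{Conclusion.}

Since $z$ may contain any polynomial in $x$, \eqref{eq:van} holds for $D^w_{X,+}$. Apply theorem~\ref{thm:struct} and separate the classes $K$ by uniqueness of the decomposition. The first equation becomes
$$
S_K\big((x-2)\,a\,e_K(D)\big)=0,\qquad a\in\cO\otimes\Lambda^*\ker\phi .
$$
As $\Lambda^*H_1(X)=\Lambda^*\ker\phi\oplus\ell\,\Lambda^*\ker\phi$, the other two become $S_K((\phi\cap D)\,a\,e_K(D))=0$ for all $a\in\cA$. Now $e_K(D)$ is a unit, so
$$
S_K\big((\phi\cap D)\,a\big)=0,\qquad a\in\cA,\ D\in H_2(X).
$$
These statements do not involve $w$. Theorem~\ref{thm:struct} and \eqref{eq:sym} turn them into assertions (1) and (2) for every $w$. \qed

\medskip
It remains to find admissible classes.

\begin{prop}\label{prop:adm}
A primitive class $\phi\in H^1(X;\ZZ)$ is admissible in each of the following cases.
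\begin{enumerate}
\item $\phi\cup\psi$ is odd for some $\psi\in H^1(X;\ZZ)$.
\item $b_1\leq b^+$.
\item $\phi$ is dual to a connected hypersurface $Y$ with no $2$-torsion in $H_1(Y;\ZZ)$.
\end{enumerate}
\end{prop}

\begin{proof}
Any hypersurface dual to $\phi$ can be made connected by adding tubes. Indeed, join two components whenever they face the same complementary region with the same coorientation. When this is no longer possible, the dual graph is a directed cycle, and its length is $1$ because $\phi$ is primitive. In case (1), the surface dual to $\psi|_Y$ in such a connected $Y$ is odd.

For the other cases it is enough to find, in some blow-up, an embedded surface $\Sigma$ with $\phi|_\Sigma=0$ which either has $\Sigma^2>0$, or is odd with $\Sigma^2=0$. Blowing up $\Sigma^2$ points on $\Sigma$ reduces the first situation to the second. In the second, $\phi$ is represented by a map to the circle which equals $(p,\xi)\mapsto e^{\ima\operatorname{Re}\xi}$ on a neighbourhood $\Sigma\times D^2$. A regular level set contains a copy of $\Sigma$, and we add the tubes away from it.

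\smallskip
\emph{Case} (2). Here $\chi+\sigma=2(1-b_1+b^+)>0$. Let $\hat X$ be the infinite cyclic cover defined by $\phi$, with deck transformation $T$. Let $\mathcal P$ be the quotient of $H_2(\hat X;\QQ)$ by its $\QQ[T^{\pm1}]$-torsion. By Poincar\'e duality, the equivariant intersection form $h$ is non-singular on this free module. So it specialises to a non-degenerate Hermitian form at every point $T$ of the unit circle.

For all but finitely many $T$, this is the intersection form of $X$ with twisted coefficients. That form has rank at least $\chi$, and it has signature $\sigma$ by the index theorem. Hence it has positive vectors. By non-degeneracy the same is true for every $T$ on the circle.

The positive vectors of a complex Hermitian form make up a connected set. We can therefore choose a positive vector $a(T)$ continuously on the upper half circle, real at $T=\pm1$, and extend it by $a(\bar T)=\overline{a(T)}$. Approximating uniformly by rational Laurent polynomials, we get $a\in\mathcal P$ with $h(a,a)>0$ on the whole circle.

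The smooth function $h(a,a)^{-1/2}$ has an absolutely convergent Fourier series with real coefficients. Multiply $a$ by a rational Laurent polynomial close to this function in the $\ell^1$ norm, and clear denominators. We obtain a class $a\in H_2(\hat X;\ZZ)$ whose intersection numbers $h_j=a\cdot T^ja$ satisfy
$$
h_0>2\sum_{j>0}|h_j| .
$$

Represent $a$ by a generic connected embedded surface $\hat S$. Its projection to $X$ is immersed with normal Euler number $h_0$, and its double points correspond to the points of $\hat S\cap T^j\hat S$, $j>0$. Two such points with the same $j$ and opposite signs can be removed by adding a tube to $\hat S$ along an arc in $T^j\hat S$ which avoids the other double points. This does not change $a$. So we may assume that there are exactly $\sum_{j>0}|h_j|$ double points. Blowing them up gives an embedded surface of square $h_0-2\sum_{j>0}|h_j|>0$, on which $\phi$ vanishes.

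\smallskip
\emph{Case} (3). We use the exact sequence $H_2(X\setminus Y;\ZZ)\to H_2(X;\ZZ)\to H_1(Y;\ZZ)$. If $H_2(Y)\to H_2(X)$ is zero, the second map in the sequence vanishes rationally, so $X\setminus Y$ contains a surface of positive square. Otherwise take an integral class, primitive modulo torsion, which lies rationally in the image of $H_2(Y)$. It is odd, it has square zero, and its image in $H_1(Y;\ZZ)$ is torsion. So an odd multiple of it is represented in $X\setminus Y$.
\end{proof}

\noindent\emph{Proof of theorem~\ref{thm:main}.} Admissible classes span $H^1(X)$. If $b_1\leq b^+$, this is proposition~\ref{prop:adm}(2). If $\phi\cup\psi$ is odd, apply proposition~\ref{prop:adm}(1) to the primitive classes underlying the elements of $\phi+2H^1(X;\ZZ)$. Choose a basis $\phi_1,\dots,\phi_{b_1}$ of admissible classes. Part (2) now follows from theorem~\ref{thm:van}(2) by linearity in $\phi$.

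A monomial of degree $j<b_1$ in the dual basis of $H_1(X)$ lies in $\Lambda^*\ker\phi_k$ for some $k$. By theorem~\ref{thm:van}(1), $D^w_X$ therefore vanishes on $(x^2-4)\Aev(X)\otimes\Lambda^jH_1(X)$. Separating the classes $K$ and putting $D=0$, we find that $S_K$ vanishes on $(x-2)\cO\otimes\Lambda^jH_1(X)$. In the same way it vanishes on $I(X)\cA$, and so on all multiples of $\theta(D)$. Thus for $z\in\Lambda^jH_1(X)$ we may put $\theta=0$ and $x=2$ in theorem~\ref{thm:struct}. Together with \eqref{eq:sym}, this gives part (1).

If the cup product is non-zero, then $I(X)\neq0$. A generator of $\Lambda^{b_1}H_1(X)$ is then a multiple of an element of $I(X)$, so the invariants vanish in top exterior degree. With part (1), this shows that $X$ is of simple type. If $I(X)=H_1(X)$, part (2) gives strong simple type. \qed

\medskip
\noindent\emph{Proof of corollary~\ref{cor:pi}.} Put $\pi=\pi_1(X)$. Then $H^1(X;\ZZ)=H^1(\pi;\ZZ)$, and $H_2(X;\ZZ)\to H_2(\pi;\ZZ)$ is onto by Hopf's theorem. For the groups in question, each primitive $\phi$ has a partner $\psi$ such that $\phi\cup\psi$ takes the value $1$ on some class in $H_2(\pi;\ZZ)$. The same is therefore true on $X$. So $\phi\cup\psi$ is odd and $I(X)=H_1(X)$, and theorem~\ref{thm:main}(3) applies. \qed

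\end{document}
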